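\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Secondary instability for stratified fluids]{Secondary instability of the Couette flow\\ in the 2D stably stratified regime}
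\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that inviscid damping breaks down for the nonlinear 2D Boussinesq equations near the stably stratified Couette flow, at every Richardson number above the Miles--Howard threshold $1/4$. For each Gevrey index $1/2\le s<2/3$ we construct finite energy perturbations of size $\eps$ which undergo a secondary Kelvin--Helmholtz instability at a time of order $\eps^{-1/(2-3s)}$. At that time the vertical velocity is as large as the whole perturbation, up to an arbitrarily small power of $t$, whereas linear theory makes it smaller by a factor $t$. Consequently, the exponent of the known nonlinear stability time $\eps^{-2}$ cannot be improved in the class $s>1/2$, and the regularity which gives global damping in a homogeneous fluid does not do so in a stratified one. If the Gevrey norm is based on $L^1$ in frequency, the instability occurs for all $s<3/4$.
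\end{abstract}

\tableofcontents

\section{Introduction}
We study the long-time behavior of small perturbations of the Couette flow $(y,0)$ in an ideal fluid whose density decreases linearly with height. In the Boussinesq approximation, the perturbations $u=(u^x,u^y)$ of the velocity and $b$ of the (scaled) density satisfy
\begin{equation}\label{eq:B}
\begin{aligned}
(\de_t+y\de_x)u+u^ye_1+u\cdot\nabla u+\nabla P&=-Nb\,e_2,\qquad \nabla\cdot u=0,\\
(\de_t+y\de_x)b+u\cdot\nabla b&=Nu^y,
\end{aligned}
\end{equation}
on $\T\times\R$. Here $R=N^2$ is the Richardson number, and we write $\omega=\de_xu^y-\de_yu^x$. We always assume the Miles--Howard condition $R>1/4$ \cite{Miles,Howard}.

The linearized problem is well understood. After the predictions of Hartman \cite{Hartman}, Yang and Lin \cite{YL} and Bianchini, Coti Zelati and Dolce \cite{BCD} showed that the $x$-dependent parts $u^x_{\neq}$ and $b_{\neq}$ decay like $t^{-1/2}$, and $u^y$ like $t^{-3/2}$. At the same time the vorticity grows like $t^{1/2}$ \cite{BCD}. Linear results in a bounded channel can be found in \cite{CN,EN}.

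For the nonlinear problem, let $\xi=(k,\eta)$ be the Fourier variable and set
\[
\|g\|_{\cG^{\lambda,s}}^2=\sum_k\int_\R \e^{2\lambda|\xi|^s}|\widehat g(\xi)|^2\dd\eta,\qquad
\|g\|_{\cW^{\lambda,s}}=\sum_k\int_\R \e^{\lambda|\xi|^s}|\widehat g(\xi)|\dd\eta .
\]
Bedrossian, Bianchini, Coti Zelati and Dolce \cite[Theorem 1]{BBCD} proved that, for $s>1/2$ and mean-free data of size $\eps$ in $\cG^{\lambda,s}$, the linear behavior persists for $t\le c\,\eps^{-2}$. In particular, on this interval
\begin{equation}\label{eq:BBCD}
\|u^x_{\neq}\|_{L^2}\lesssim\eps\jap t^{-\frac12},\qquad \|u^y\|_{L^2}\lesssim\eps\jap t^{-\frac32},\qquad \|\de_x^m\omega\|_{L^2}\lesssim_m\eps\jap t^{\frac12}\quad(m\ge0),
\end{equation}
the last bound being a consequence of their Gevrey estimate on the vorticity profile. In a homogeneous fluid, the same regularity $s>1/2$ yields inviscid damping for all times \cite{BM}. The authors of \cite{BBCD} expected instead that, after the time $\eps^{-2}$, a secondary instability would take the stratified solution out of the linear regime, and they left this question open. Here we prove that such an instability takes place.

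\subsection{Secondary instability and main results}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $R>1/4$, $1/2\le s<2/3$ and $\lambda,\nu>0$. There is $C>1$ such that, for every sufficiently small $\eps>0$, system \eqref{eq:B} has a solution $(u,b)\in C([0,t_*];H^\infty)$ with
\[
\|(u,b)(0)\|_{\cG^{\lambda,s}}\le\eps,\qquad C^{-1}\eps^{-\frac1{2-3s}}\le t_*\le C\eps^{-\frac1{2-3s}},
\]
for which
\begin{equation}\label{eq:main}
\|u^y(t_*)\|_{L^\infty}\ge\eps\,t_*^{-s-\nu}\qquad\text{and}\qquad \|u^y(t_*)\|_{L^\infty}\ge t_*^{-\nu}\,\|(u,b)(t_*)\|_{L^\infty}.
\end{equation}
The initial data are real analytic and mean-free.
\end{theorem}

Mean-free means that $\widehat\omega$ and $\widehat b$ tend to zero as $\xi\to0$. The first inequality in \eqref{eq:main} should be compared with the linear rate $\eps t^{-3/2}$. The second says that the flow has ceased to be almost horizontal. The case $s=1/2$ also covers all weaker Gevrey and Sobolev norms, with $t_*\approx\eps^{-2}$.

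\begin{corollary}\label{cor:sharp}
Let $R>1/4$, $1/2\le s<2/3$, $\lambda>0$ and $\gamma>1/(2-3s)$. The bounds \eqref{eq:BBCD} do not hold on $0\le t\le\eps^{-\gamma}$ uniformly over small $\eps$ and mean-free data of size $\eps$ in $\cG^{\lambda,s}$. In particular, they do not hold globally in time for $1/2<s<2/3$, and for each $\gamma>2$ they fail before the time $\eps^{-\gamma}$ for some $s>1/2$.
\end{corollary}

The restriction $s<2/3$ reflects the $L^2$ cost of a wave that occupies a tall region. The norm $\cW^{\lambda,s}$ does not see this cost, and the same construction gives more.

\begin{theorem}\label{thm:W}
Let $R>1/4$, $1/2\le s<3/4$ and $\lambda,\nu>0$. For every sufficiently small $\eps>0$, system \eqref{eq:B} has a solution in $C([0,t_*];H^\infty)$ with $\|(u,b)(0)\|_{\cW^{\lambda,s}}\le\eps$ and $t_*\approx\eps^{-2/(3-4s)}$ such that
\[
\|u^y(t_*)\|_{L^\infty}\ge\eps\,t_*^{-\frac12-\nu}\qquad\text{and}\qquad \|u^y(t_*)\|_{L^\infty}\ge t_*^{-\nu}\,\|(u,b)(t_*)\|_{L^\infty}.
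\]
\end{theorem}

\begin{remark}
The perturbation itself stays small in $L^\infty$ up to the time $t_*$, and we do not describe it afterwards. What the instability destroys is the structure and the rates of inviscid damping. We prove no stability statement. The heuristics below suggest that $3/4$ is the true threshold in both scales of spaces, but we do not establish this.
\end{remark}

\subsection{Proof strategy and comparison with previous works}
At a large time $T$, a wave of initial amplitude $a$ has been tilted into a stack of shear layers, of thickness $1/T$ and vorticity $\delta=aT^{1/2}$. If $\delta\gg1$, these layers dominate both the background shear and the stratification. One then expects Kelvin--Helmholtz modes of horizontal wave number $k\approx T$ to grow at rate $\delta$ during a time of order $T$, hence by a factor $\e^{c\delta T}$. Such a mode had vertical frequency $\eta\approx T^2$ at time zero, so a Gevrey perturbation can contain it with amplitude $\e^{-C\lambda T^{2s}}$. The instability wins if $aT^{3/2}\gg T^{2s}$, which is possible exactly when $s<3/4$.

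Three difficulties have to be overcome. First, the wave must be constructed when $\delta\gg1$, which is beyond the range of \cite{BBCD}. We solve backwards from time $T$ with no mean flow at that time, so that no nonlinear change of coordinates is needed. Final value problems were used for Landau damping in \cite{CM}.

Second, the linearization around the wave is not autonomous, and the phase between neighboring layers changes on a time scale of order one. We choose a wave with one thin layer per period, close to Rayleigh's piecewise linear profile \cite{Rayleigh}. Its unstable eigenvalue hardly depends on that phase, and it has a sharp short-wave cutoff. The cutoff is what makes the growth forward in time exceed the growth backward in time. To keep the unstable packet inside the wave, we give the latter a height of order $\delta$. This costs $\delta^{1/2}$ in $L^2$ and turns $3/4$ into $2/3$.

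Third, we have no sharp bound on the linearized propagator. We use a high order expansion as in Grenier \cite{Grenier}, but we do not show that its first term dominates. We stop when the largest term reaches size one, and rule out cancellations by varying the amplitude. High norms are recovered from a low one in the spirit of \cite{BGS,Lin}.

The closest work in method is that of Deng and Masmoudi \cite{DM}, who proved instability of the homogeneous Couette flow for $s<1/2$. We take from it the general scheme: a smooth background, a high frequency packet prescribed at an intermediate time and evolved in both directions, localization by exponential weights, and a Taylor expansion. The growth in \cite{DM} is due to a chain of echoes, which is harmless for $s>1/2$, so the mechanism here is necessarily different. For \eqref{eq:B}, Zillinger \cite{Z2} studied explicit waves that reach size one at time $\eps^{-2}$, and proved upper bounds for a simplified linearization around them. Echo chains for a linearized viscous problem are constructed in \cite{Z1}. The breaking of internal waves by a shear has been studied numerically, for instance in \cite{HTC}.

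\subsection{Organization of the paper}
Section \ref{sec:prelim} introduces the moving frame and the shear layer. The primary wave is constructed in Section \ref{sec:wave}, and its linear instability is proved in Section \ref{sec:lin}. Section \ref{sec:nonlin} treats the nonlinear problem and contains the proofs of the results above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Change of coordinates and linearization}
Let $X=x-ty$ and $Y=y$. We keep the same letter for a function in the two frames, and $\nabla$ always denotes $(\de_x,\de_y)=(\de_X,\de_Y-t\de_X)$. Fourier transforms are taken in $(X,Y)$, with $g=\int\widehat g(\xi)\e^{i(kX+\eta Y)}\dd\xi$, where $\int\dd\xi=\sum_k\int\dd\eta$. The symbol of $\nabla$ is $in_t$, with
\[
n_t(\xi)=(k,\eta-kt),\qquad q=q(t,\xi)=|n_t(\xi)|.
\]
The projection $\Q$ onto gradients has symbol $n_t\otimes n_t/q^2$. If $\nabla\cdot u=0$, then $u\cdot\nabla=v\cdot\nabla_{X,Y}$, where $v=(u^x-tu^y,u^y)$ is divergence free in $(X,Y)$. Since $\widehat u\perp n_t$,
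\begin{equation}\label{eq:uv}
|\widehat v|=\frac{|\xi|}{q}|\widehat u|,\qquad |\widehat u(\xi_1)\cdot n_t(\xi_2)|=\frac{|\xi_1\wedge\xi_2|}{q(t,\xi_1)}|\widehat u(\xi_1)|.
\end{equation}
The only result on \eqref{eq:B} that we import is the following.

\begin{lemma}[{\cite[Theorem 3.1]{BCD}}]\label{lem:BCD}
Let $R>1/4$ and let $(u,b)$ solve the linearization of \eqref{eq:B} at zero. For $k\ne0$ and $t,t'\ge0$,
\[
q(t,\xi)^{\frac12}|(\widehat u,\widehat b)(t,\xi)|\approx q(t',\xi)^{\frac12}|(\widehat u,\widehat b)(t',\xi)|,
\]
with constants depending only on $R$. The modes $k=0$ are constant in time.
\end{lemma}

Let $\bar f=(\bar u,\bar b)$ be a smooth solution of \eqref{eq:B}, and set $\cT=\de_t+y\de_x+\bar u\cdot\nabla$. For divergence free fields one has $\nabla\cdot(u\cdot\nabla w)=\nabla\cdot(w\cdot\nabla u)$. Eliminating the pressure with this identity, the linearization at $\bar f$ for $f=(w,\beta)$ becomes
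\begin{equation}\label{eq:L}
\cT w=(2\Q-1)(w^ye_1+w\cdot\nabla\bar u)-N(1-\Q)\beta e_2,\qquad \cT\beta=Nw^y-w\cdot\nabla\bar b.
\end{equation}
We abbreviate it as $\de_tf=\cL f$. It is well posed in $H^\infty$ in both time directions, and it transports $\nabla\cdot w$. The function $\bar f+f$ solves \eqref{eq:B} if and only if $\nabla\cdot w=0$ and
\begin{equation}\label{eq:NL}
\de_tf=\cL f+\cB(f,f),\qquad \cB(f,f')=-\big((1-\Q)(w\cdot\nabla w'),\ w\cdot\nabla\beta'\big).
\end{equation}

\subsection{The shear layer and the frozen operators}
Given a smooth real function $U$ on $\T$, $\kappa>0$ and $\vartheta\in\R$, define on $L^2(\T;\mathbb C^3)$
\begin{equation}\label{eq:frozen}
L_{\kappa,\vartheta}f=-i\kappa Uf+\big((1-2\Q_{\kappa,\vartheta})(U'w^ye_1),\,0\big),\qquad f=(w,\beta).
\end{equation}
Here $\Q_{\kappa,\vartheta}$ projects the $k$-th Fourier coefficient orthogonally onto $(\kappa,\vartheta-k)$. These operators are bounded and locally Lipschitz in $(\kappa,\vartheta)$, and
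\begin{equation}\label{eq:shift}
L_{\kappa,\vartheta+1}=\e^{iX}L_{\kappa,\vartheta}\e^{-iX}.
\end{equation}
Rayleigh's growth rate is
\[
\sigma(m)=\tfrac12\big(\e^{-4m}-(2m-1)^2\big)_+^{1/2},\qquad m>0.
\]
It is strictly decreasing on $[1/2,m_0]$ and vanishes for $m\ge m_0$, where $m_0>1/2$ solves $2m_0-1=\e^{-2m_0}$.

\begin{lemma}\label{lem:layer}
Let $c_0>0$ and let $I\subset(0,\infty)$ be a compact interval. There are $h>0$ and a real trigonometric polynomial $U$, with zero mean and $|U'|\le1$, such that for all $m\in I$ and $\vartheta\in\R$:
\begin{enumerate}
\item[(a)] the spectrum of $L_{m/h,\vartheta}$ lies within distance $c_0$ of $i\R\cup\{\pm\sigma(m)\}$;
\item[(b)] if $\sigma(m)\ge4c_0$, there is an eigenvalue within distance $c_0$ of $\sigma(m)$. Its eigenvectors satisfy $\beta=0$ and $\Q_{m/h,\vartheta}w=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\Q_{\kappa,\vartheta}e_1$ is compact. Hence $L_{\kappa,\vartheta}$ is a compact perturbation of multiplication by a triangular matrix with diagonal $-i\kappa U$, and its spectrum off $i\R$ consists of eigenvalues. Let $\zeta=-i\kappa c\notin i\R$ be one of them. Clearly $\beta=0$. Put $z=-X$, $V(z)=U(-z)$, and multiply $w$ by $\e^{i\vartheta z}$. The divergence $d=i\kappa w^x+\de_zw^y$ satisfies $(V-c)d=0$, so it vanishes. Thus $w=(-\varphi',i\kappa\varphi)$, and the eigenvalue problem is equivalent to Rayleigh's equation
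\begin{equation}\label{eq:Ray}
(V-c)(\varphi''-\kappa^2\varphi)=V''\varphi,\qquad \varphi(z+2\pi)=\e^{2\pi i\vartheta}\varphi(z).
\end{equation}
With $\varphi=(V-c)g$, the equation reads $g'=(V-c)^{-2}P$, $P'=\kappa^2(V-c)^2g$. This system has a monodromy matrix $\mathsf M$ of determinant one, and \eqref{eq:Ray} has a nonzero solution if and only if
\[
\mathcal D_V(\zeta,\kappa,\vartheta):=\operatorname{tr}\mathsf M-2\cos2\pi\vartheta=0.
\]
The function $\mathcal D_V$ is holomorphic in $\zeta\notin i\R$ and depends continuously on $V$ in the uniform norm.

Let $V_h$ be the odd periodic Lipschitz function with slope $1$ on $|z|<h$ and slope $-h/(\pi-h)$ on $h<|z|<\pi$. Its derivative jumps by $\mp j_h$ at $\pm h$, where $j_h=\pi/(\pi-h)$. With
\[
\Gamma(z)=\frac1{2\kappa}\sum_{n\in\mathbb Z}\e^{2\pi in\vartheta}\e^{-\kappa|z-2\pi n|},
\]
the solutions of \eqref{eq:Ray} for $V_h$ are $\varphi=-A_+\Gamma(\cdot-h)-A_-\Gamma(\cdot+h)$ with $(\pm h-c)A_\pm=\mp j_h\varphi(\pm h)$. Since $\Gamma(-z)=\overline{\Gamma(z)}$, this $2\times2$ system has a nonzero solution exactly when
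\[
\zeta^2=j_h^2|\kappa\Gamma(2h)|^2-\big(\kappa h-j_h\kappa\Gamma(0)\big)^2 .
\]
The right-hand side is real. For $\kappa=m/h$ and $h\to0$ it tends to $\frac14\e^{-4m}-(m-\frac12)^2$, uniformly in $m\in I$ and $\vartheta$. Fix $h<1$ so small that the zeros of $\mathcal D_{V_h}$ satisfy (a) and the first part of (b) with distance $c_0/2$ in place of $c_0$.

The Fej\'er means of $V_h$ converge uniformly to $V_h$, have zero mean, and have derivative bounded by $1$. The corresponding operators are uniformly bounded, and $(m,\vartheta)$ ranges in the compact set $I\times\R/\mathbb Z$. By Hurwitz's theorem, (a) and (b) hold when $V$ is a Fej\'er mean of sufficiently high order.
\end{proof}

We also need a classical Lyapunov construction, see \cite{DK}.

\begin{lemma}\label{lem:Lyap}
Let $A$ be a Lipschitz family of bounded operators on a Hilbert space, indexed by a compact rectangle, with no spectrum on $i\R$. There is a Lipschitz family of bounded self-adjoint operators $H$ such that $HA+A^*H\ge1/2$. Moreover, $\jap{H\varphi,\varphi}>0$ if $\varphi$ is an eigenvector whose eigenvalue has positive real part, and $H\le-c<0$ if the whole spectrum lies in the left half-plane. The construction commutes with unitary conjugations.
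\end{lemma}

\begin{proof}
Let $P_\pm$ be the Riesz projections for the right and left half-planes, and let $S_\pm(\tau)=\e^{\mp\tau A}P_\pm$. By their contour integral representation, these operators and their Lipschitz constants decay exponentially as $\tau\to+\infty$. Set $H=\int_0^\infty(S_+^*S_+-S_-^*S_-)\dd\tau$. Then $HA+A^*H=P_+^*P_++P_-^*P_-\ge1/2$, and the other claims follow from the formula.
\end{proof}

\subsection{Notation and conventions}\label{sub:not}
We now fix the profile, in terms of $R$ only. Let
\[
\mu=\sqrt{R-1/4},\qquad \alpha(\tau)=\tau^{1/2}\cos(\mu\log\tau).
\]
Choose $\tau_0<1$ such that $\alpha\ge1/2$ on $[\tau_0,1]$ and $m_0\tau_0^2\ge1/2$. Put $m(\tau)=m_0\tau_0^2/\tau^2$ and $\sigma_\tau=\sigma(m(\tau))$. Then $\sigma_\tau$ vanishes for $\tau\le\tau_0$ and increases on $[\tau_0,1]$. Define $\Sigma$, $c_0$ and $\tau_1\in(\tau_0,1)$ by
\[
\Sigma=\int_{\tau_0}^1\sigma_\tau\dd\tau,\qquad c_0=\frac{\Sigma}{100},\qquad \sigma_{\tau_1}=4c_0.
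\]
Let $h$ and $U$ be given by Lemma \ref{lem:layer} with $I=m([c_0,1])$, and let $\kappa(\tau)=m(\tau)/h$. Finally, fix an even function $\chi$ with $0\le\widehat\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$, so that $|\chi|\le1$.

We use the following conventions.
\begin{itemize}
\item A number $\nu\in(0,1/10)$ is fixed. The parameters are a large time $T$, a vorticity $\delta$ and a height $\ell$, with
\begin{equation}\label{eq:par}
1\le\delta\le T^{\frac12-\nu},\qquad \ell\ge\delta,\qquad a:=\delta T^{-\frac12}\le T^{-\nu},\qquad G:=\delta T=aT^{\frac32}.
\end{equation}
\item Implicit constants never depend on $T$, $\delta$, $\ell$. In Sections \ref{sec:wave} and \ref{sec:lin} they depend only on $R$. The symbol $o(\cdot)$ refers to $T\to\infty$, uniformly in $\delta$ and $\ell$.
\item A quantity is \emph{negligible} if it is $o(\e^{-MG})$ for every fixed $M$.
\item $\|\cdot\|$ is the $L^2$ norm, and $\chi_\ell=\chi(Y/\ell)$.
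\end{itemize}

\section{The primary wave}\label{sec:wave}
In this section we construct a solution that follows the linear dynamics up to time $T$, although its vorticity reaches the size $\delta$. Let $|\xi|_\ell=|k|+\ell|\eta|$ and $\mathsf E(\xi)=\ell\,\e^{-\frac34|\xi|_\ell}$.

\begin{proposition}\label{prop:wave}
Assume \eqref{eq:par}, with $T$ large. System \eqref{eq:B} has a real, mean-free solution $\bar f=(\bar u,\bar b)$ on $[0,T]$ such that
\begin{equation}\label{eq:wave1}
|\widehat{\bar f}|\lesssim\frac{a\,\mathsf E}{\jap t^{1/2}},\qquad |\widehat{\bar u^y}|\lesssim\frac{a\,\mathsf E}{\jap t^{3/2}},\qquad |\widehat{\bar v}|\lesssim\frac{a\log^2T\ \mathsf E}{\jap t^{3/2}}.
\end{equation}
Moreover, with $\alpha=\alpha(t/T)$ and $U=U(X)$,
\begin{equation}\label{eq:wave2}
\|\de_y\bar u^x+\delta\alpha U'\chi_\ell\|_{L^\infty}=o(\delta)\ \text{ on }[0,T],\qquad
\|t^2\bar u^y-\delta\alpha U\chi_\ell\|_{L^\infty}=o(\delta)\ \text{ on }[c_0T,T].
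\end{equation}
\end{proposition}

Before giving the proof we record some consequences of \eqref{eq:wave1}. With $D=T^{-1}\nabla$, for every $j\ge0$, $2\le r\le\infty$ and $t\le T$,
\begin{gather}
\|\bar f(0)\|_{\cW^{1/2,1}}+\ell^{-\frac12}\|\bar f(0)\|_{\cG^{1/2,1}}\lesssim a,\qquad \|\nabla\bar f\|_{\cW^{1/2,1}}+\ell^{-\frac1r}\|\nabla\bar f\|_{L^r}\lesssim\delta,\label{eq:wave3}\\
\|D^j\nabla\bar f\|_{L^\infty}\lesssim_j\delta,\qquad \|D^j\de_x\bar f\|_{L^\infty}+\|D^j\nabla\bar u^y\|_{L^\infty}\lesssim_j1.\label{eq:wave4}
\end{gather}

\begin{proof}[Proof of Proposition \ref{prop:wave}]
\emph{The linear solution.} The linearized equations are $\de_t\widehat\omega=-iNk\widehat b$ and $\de_t\widehat b=-iNk\widehat\omega/q^2$. They are solved by $\widehat\omega=\mathsf y(t-\eta/k)$ whenever $\mathsf y''+R\,\mathsf y/(1+t^2)=0$. This equation has a regular singular point at infinity, with a solution $t^{1/2+i\mu}(1+O(t^{-2}))$. Let $\mathsf y_T$ be the real part of $T^{-i\mu}$ times this solution. Uniformly in $T$ and $t\ge-1$ we have $|\mathsf y_T|+\jap t|\mathsf y_T'|\lesssim\jap t^{1/2}$, and $\mathsf y_T(t)=T^{1/2}\alpha(t/T)+O(1)$ for $t\ge0$. Define the real linear solution $f_{\rm lin}$ by
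\[
\widehat\omega_{\rm lin}=a\,\mathsf y_T(t-\eta/k)\,\widehat{U'}(k)\,\ell\,\widehat\chi(\ell\eta),\qquad \widehat b_{\rm lin}=\frac i{Nk}\de_t\widehat\omega_{\rm lin}.
\]
On its Fourier support, $1\le|k|\lesssim1$, $|\eta|\le1/\ell$ and $q\approx\jap t$. It satisfies \eqref{eq:wave2} with errors $O(a)$, because $\de_yu^x=\de_xu^y-\omega$ and $\widehat{u^y}=-ik\widehat\omega/q^2$.

\emph{The fixed point.} We solve \eqref{eq:B} backwards from $\bar f(T)=f_{\rm lin}(T)$, in the unknown
\[
W=(1+t)\,\tilde q^{-\frac12}\,\widehat{\bar f},\qquad \tilde q=q+\ell^{-1}.
\]
With $\jap\xi_\ell=1+|\xi|_\ell$, the norm is
\[
\|W\|_*=\sup_{t\le T,\ \xi}\ \ell^{-1}\jap\xi_\ell^4\,\e^{\lambda(t)|\xi|_\ell}|W(t,\xi)|,\qquad \lambda(t)=1+\frac{\log(1+t)}{\log(1+T)}.
\]
The linear solution satisfies $\|W_{\rm lin}\|_*\lesssim a$.

By \eqref{eq:uv}, the quadratic term in the equation for $W$ is bounded by
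\[
\frac1{1+t}\int\mathcal K\,|W(\xi_1)||W(\xi_2)|\dd\xi_1,\qquad \mathcal K=\frac{|\xi_1\wedge\xi_2|}{q_1}\Big(\frac{\tilde q_1\tilde q_2}{\tilde q}\Big)^{\frac12},\qquad \xi_1+\xi_2=\xi.
\]
We claim that $\mathcal K\lesssim\ell^{-1/2}\jap{\xi_1}_\ell\jap{\xi_2}_\ell$. Indeed, $\tilde q_1\tilde q_2/\tilde q\le\tilde q_1+\tilde q_1^2/\tilde q$. If $k_1\ne0$, this is $\lesssim\ell q_1^2$, and $|\xi_1\wedge\xi_2|\le\ell^{-1}|\xi_1|_\ell|\xi_2|_\ell$. If $k_1=0$, then $|\xi_1\wedge\xi_2|/q_1=|k_2|$, so we may assume $k=k_2\ne0$. In that case $\tilde q\ge1$ and $\tilde q_1=\jap{\xi_1}_\ell/\ell$, which proves the claim. Since $\jap\cdot_\ell^{-3}*\jap\cdot_\ell^{-3}\lesssim\ell^{-1}\jap\cdot_\ell^{-3}$, the quadratic term is bounded by
\begin{equation}\label{eq:quad}
\frac{C\ell^{-1/2}}{1+t}\ \ell\jap\xi_\ell^{-3}\e^{-\lambda(t)|\xi|_\ell}\|W\|_*^2 .
\end{equation}

Let $t\le t'$ and $\rho=\log\frac{1+t'}{1+t}$. For $k\neq0$, Lemma \ref{lem:BCD} bounds the linear propagator of $W$ from $t'$ to $t$ by a constant times
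\[
\frac{q(t')/(1+t')}{q(t)/(1+t)}\le1+2|\xi|\rho .
\]
This inequality follows from $n_t/(1+t)=(0,-k)+(k,\eta+k)/(1+t)$ and $q\ge1$. For $k=0$ the propagator is $\e^{-\rho}\le1$. Now
\[
\jap\xi_\ell\int_0^{\log(1+T)}(1+|\xi|_\ell\,\rho)\,\e^{-\rho|\xi|_\ell/\log(1+T)}\dd\rho\lesssim\log^2T .
\]
Together with \eqref{eq:quad}, this shows that the Duhamel term is a bilinear map of norm $\lesssim\ell^{-1/2}\log^2T$ for $\|\cdot\|_*$. As $a\log^2T=o(1)$, the contraction principle gives a real solution with
\begin{equation}\label{eq:diff}
\|W-W_{\rm lin}\|_*\lesssim a^2\ell^{-\frac12}\log^2T .
\end{equation}

\emph{The estimates.} For $k\ne0$ we have $\jap t/\jap\xi\lesssim q\lesssim\jap t\jap\xi$. With \eqref{eq:uv}, this gives \eqref{eq:wave1} for these modes, even without the logarithm. For $k=0$ we have $W_{\rm lin}=0$, $\widehat{\bar u^y}=0$ and $\tilde q=\jap\xi_\ell/\ell$, so that
\[
|\widehat{\bar f}|\lesssim\frac{a^2\log^2T}{\ell\,(1+t)}\,\mathsf E .
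\]
This suffices, because $a/\ell\le T^{-1/2}$. In the same way, \eqref{eq:diff} contributes $O(\delta a\log^2T)=o(\delta)$ to \eqref{eq:wave2}. Finally, at $k=0$ the nonlinearity contains the factor $|\xi_1\wedge\xi_2|=|k_1\eta|$, so the solution is mean-free.
\end{proof}

\section{Linear instability of the wave}\label{sec:lin}
We now consider \eqref{eq:L}, with $\bar f$ given by Proposition \ref{prop:wave}.

\begin{proposition}\label{prop:lin}
There are $K,\delta_0\ge1$, depending only on $R$, with the following property. If $\delta\ge\delta_0$, $\ell=K\delta$ and $T$ is large, then \eqref{eq:L} has a real solution with $\nabla\cdot w=0$ such that
\[
\|f(0)\|=1,\qquad \operatorname{supp}\widehat f(0)\subset\{|\xi|\approx T^2\},\qquad \|f(T)\|_{L^2(|Y|\le\ell)}\ge\e^{\Sigma G/8}.
\]
\end{proposition}

Throughout this section we replace $\beta$ by $\delta^{-1/2}\beta$, which changes norms by at most a factor $T$. Both coupling terms between $w$ and $\beta$ are then $O(\delta^{1/2})$, and \eqref{eq:L} reads
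\begin{equation}\label{eq:LM}
\de_tf+\bar v\cdot\nabla_{X,Y}f=\cM f,\qquad \cM=\cM_0+\Q\cM_1 .
\end{equation}
Here $\Q$ acts on the velocity components. Each $\cM_i$ is a constant matrix plus a matrix function, of size $O(\delta)$ in $\cW^{1/2,1}$ by \eqref{eq:wave3}. From \eqref{eq:wave2} and \eqref{eq:wave4},
\begin{equation}\label{eq:Mmain}
\big\|\cM f-\delta\alpha\big((1-2\Q)(U'\chi_\ell w^ye_1),0\big)\big\|\le\big(C\delta^{1/2}+o(\delta)\big)\|f\|.
\end{equation}
Since $1-2\Q$ is unitary and $|\alpha U'\chi_\ell|\le1$, for large $\delta_0$ and $T$ every solution satisfies
\begin{equation}\label{eq:crude}
\|f(t)\|\le\e^{2\delta|t-t'|}\|f(t')\|,\qquad t,t'\in[0,T].
\end{equation}

\subsection{Choice of the wave packet}
By Lemma \ref{lem:layer}, the operators
\begin{align*}
A^+(\tau,\vartheta)&=\alpha(\tau)\big(L_{\kappa(\tau),\vartheta}-\tfrac12\sigma_\tau\big),&&\tau\in[\tau_1,1],\\
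A^-(\tau,\vartheta)&=-\alpha(\tau)L_{\kappa(\tau),\vartheta}-6c_0,&&\tau\in[c_0,\tau_1],
\end{align*}
have no spectrum on $i\R$, and the spectrum of $A^-$ lies in the left half-plane. Let $H^\pm(\tau,\vartheta)$ be given by Lemma \ref{lem:Lyap}. In view of \eqref{eq:shift}, they are bounded and Lipschitz uniformly in $\vartheta\in\R$.

By Lemma \ref{lem:layer}(b), $H^+(\tau_1,0)$ is positive on an eigenvector of $L_{\kappa(\tau_1),0}$. Truncating its Fourier series, we find a vector $\varphi$ such that
\begin{equation}\label{eq:cone}
\varphi=\sum_{|j|\le j_0}\varphi_j\,\e^{ijX}\big((\kappa(\tau_1),-j)^\perp,0\big),\qquad \jap{H^+(\tau_1,0)\varphi,\varphi}>0.
\end{equation}
Let $T_1=\tau_1T$, let $k_0$ be an integer nearest to $\kappa(\tau_1)T_1$, and put $\eta_0=k_0T_1$ and $\xi_0=(k_0,\eta_0)$. Since $\kappa(\tau)\tau^2$ is constant,
\begin{equation}\label{eq:eta0}
\eta_0/t^2=\kappa(t/T)\big(1+O(T^{-1})\big).
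\end{equation}
From now on, $f$ is the complex solution of \eqref{eq:LM} on $[0,T]$ with $\beta(T_1)=0$ and
\begin{equation}\label{eq:packet}
\widehat w(T_1,k_0+j,\eta)=T^{-\frac14}\e^{-(\eta-\eta_0)^2/T}\,\varphi_j\,T_1^{-1}n_{T_1}(k_0+j,\eta)^\perp,\qquad |j|\le j_0,
\end{equation}
all other modes being zero. It is divergence free, and $\|f(T_1)\|\approx1$.

\subsection{Localization}
Let $B=\{|\xi-\xi_0|\le a^{1/2}T^2\}$.

\begin{lemma}\label{lem:freq}
The norm $\|\mathbf 1_{B^c}\jap\xi\widehat f(t)\|$ is negligible, uniformly on $[0,T]$. The same holds with $f$ replaced by $\cM_1f$.
\end{lemma}

\begin{proof}
Let $\phi(\xi)=T^{-1/2}\min(|\xi-\xi_0|,a^{1/2}T^2)$ and $\mathsf w=\jap\xi\e^{\phi}$. The difference $\phi(\xi)-\phi(\xi')$ is at most $T^{-1/2}|\xi-\xi'|$ in modulus. It vanishes unless $\xi$ or $\xi'$ lies in $B$, in which case $|\xi'|\lesssim T^2+|\xi-\xi'|$. Therefore
\[
\frac{\mathsf w(\xi)}{\mathsf w(\xi')}\lesssim\e^{|\xi-\xi'|/2},\qquad |\xi'|\,\Big|\frac{\mathsf w(\xi)}{\mathsf w(\xi')}-1\Big|\lesssim T^{\frac32}\e^{|\xi-\xi'|/2}.
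\]
By Young's inequality, the first bound shows that $\cM$ and $\cM_1$ have norm $O(\delta)$ on the weighted space. The second controls the commutator of $\mathsf w$ with the skew-symmetric transport term. Using \eqref{eq:wave1},
\[
\Big|\frac{\dd}{\dd t}\|\mathsf w\widehat f\|\Big|\lesssim\big(\delta+T^{\frac32}a\log^2T\,\jap t^{-\frac32}\big)\|\mathsf w\widehat f\|.
\]
Since $\|\mathsf w\widehat f(T_1)\|\lesssim T^2$, we get $\|\mathsf w\widehat f(t)\|\le\e^{CG\log^2T}$. Outside $B$ we have $\phi=Ga^{-1/2}\ge GT^{\nu/2}$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:space}
There is $K_1\geq 1$, depending only on $R$, such that $\|f(t)\|_{L^2(|Y|\ge K_1\delta)}\le\e^{-G}$ for $t\in[c_0T,T]$.
\end{lemma}

\begin{proof}
Let $c_*=\min(1,\kappa(1)/10)$, $r=c_*T$ and $\psi(Y)=r\min(|Y|,K_1\delta)$. The constants below do not depend on $K_1$. A convolution in $Y$ is bounded on the space with norm $\|\e^\psi\cdot\|$ if its kernel is integrable against $\e^{r|Y|}$.

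On the $k$-th mode, $\Q-e_2\otimes e_2$ has symbol
\[
\frac1{q^2}\begin{pmatrix}k^2&k(\eta-kt)\\k(\eta-kt)&-k^2\end{pmatrix},
\]
and its kernel is bounded by $C|k|\e^{-|k||Y|}$. Hence it is uniformly bounded on the weighted space for $|k|\ge2r$. For $0<|k|<2r$ we split
\[
q^{-2}=\int_0^{T^{-2}}\e^{-\tau q^2}\dd\tau+q^{-2}\e^{-q^2/T^2}.
\]
The first term produces a kernel bounded by
\[
C\int_0^{T^{-2}}\big(k^2+|k|\tau^{-\frac12}\big)\tau^{-\frac12}\e^{-Y^2/(8\tau)}\dd\tau,
\]
whose integral against $\e^{r|Y|}$ is $O(1)$. The second produces a bounded multiplier which is $O(\e^{-cT^2})$ on $B$, because there $|\eta-kt|\ge\eta_0/2$. Applied to $\cM_1f$, it gives a negligible function, by Lemma \ref{lem:freq} and \eqref{eq:crude}.

Next, $|\bar v\cdot\nabla_{X,Y}\psi|\le r|\bar u^y|\lesssim1$ for $t\ge c_0T$, and $\psi\le c_*K_1G$. We conclude that
\[
\Big|\frac{\dd}{\dd t}\|\e^\psi f\|\Big|\le C\delta\|\e^\psi f\|+\text{negligible}.
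\]
The packet \eqref{eq:packet} is $\e^{i\eta_0Y-TY^2/4}$ times an affine function of $Y$, so $\|\e^\psi f(T_1)\|\le\e^{CT}$. Thus $\|\e^\psi f(t)\|\le\e^{CG}$, and it suffices to take $c_*K_1\ge C+1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}
Take $\ell=K\delta$ with $K\ge K_1$. Let $F(t,\eta)\in L^2(\T;\mathbb C^3)$ be the Fourier transform of $f$ in $Y$, cut off to $|\eta-\eta_0|\le a^{1/2}T^2$. We claim that on $[c_0T,T]$
\begin{equation}\label{eq:F}
\de_tF=\delta\alpha(t/T)L_{\kappa(t/T),\eta/t}F+E,\qquad \|E\|\lesssim\delta\Big(\frac{K_1}K+\delta^{-\frac12}+o(1)\Big)\|F\|+\delta\e^{-G}.
\end{equation}
To prove it, we examine the terms of \eqref{eq:LM}. We discard the frequencies of $f$ outside $B$ by Lemma \ref{lem:freq}.
\begin{itemize}
\item On $B$ we have $|k|\lesssim a^{1/2}T^2$. By \eqref{eq:wave1}, the term $\bar v^x\de_Xf$ has norm $\lesssim\delta a^{1/2}\log^2T\,\|f\|=o(\delta)\|f\|$.
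\item On $B$ we have $\eta=\eta_0(1+o(1))$. By \eqref{eq:wave2} and \eqref{eq:eta0}, $\bar u^y\de_Yf$ equals $i\delta\alpha\kappa U\chi_\ell f$ up to $o(\delta)\|f\|$.
\item The term $\cM f$ is given by \eqref{eq:Mmain}.
\item By Lemma \ref{lem:space}, $\|(1-\chi_\ell)f\|\lesssim(K_1/K)\|f\|+\e^{-G}$, so $\chi_\ell$ can be replaced by $1$.
\item With $\vartheta=\eta/t$ we have
\[
t^{-1}n_t=(\kappa,\vartheta-k)+\big(\eta t^{-2}-\kappa+(k-\vartheta)/t,\ 0\big).
\]
On the support of $F$, the last vector is $o(1)|(\kappa,\vartheta-k)|$, uniformly in $k$. Hence $\Q$ can be replaced by $\Q_{\kappa,\vartheta}$.
\end{itemize}
This proves \eqref{eq:F}.

Define
\[
J^\pm(t)=\int\jap{H^\pm(t/T,\eta/t)F,F}\dd\eta .
\]
On the support of $F$, the time derivative of $H^\pm(t/T,\eta/t)$ is $O(1)$, since $\eta/t^2\lesssim1$. For $t\ge T_1$, Lemma \ref{lem:Lyap} and \eqref{eq:F} give
\[
\frac{\dd}{\dd t}J^+\ge\delta\alpha\sigma_{t/T}J^++\Big(\frac\delta2-C\Big)\|F\|^2-C\|F\|\|E\|\ge\delta\alpha\sigma_{t/T}J^+-C\delta\e^{-2G}.
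\]
The last step holds once $K$, $\delta_0$ and $T$ are large, and it fixes $K$. The packet \eqref{eq:packet} is concentrated on $\eta/T_1=k_0+O(T^{-1/2})$. There it is $\e^{ik_0X}\varphi$ times a Gaussian, up to a relative error $o(1)$. By \eqref{eq:shift} and \eqref{eq:cone}, $J^+(T_1)\gtrsim1$. Since $\int_{\tau_1}^1\alpha\sigma_\tau\dd\tau\ge(\Sigma-4c_0)/2$, we obtain
\begin{equation}\label{eq:gain}
\|f(T)\|\gtrsim J^+(T)^{\frac12}\gtrsim\e^{(\Sigma/4-c_0)G}.
\end{equation}

On $[c_0T,T_1]$ we run the same computation backwards in time, and find
\[
-\frac{\dd}{\dd t}J^-\ge12c_0\delta J^--C\delta\e^{-2G}.
\]
Here $-J^-\approx\|F\|^2$, so $\|f(c_0T)\|\lesssim\e^{6c_0G}$. Using \eqref{eq:crude} on $[0,c_0T]$,
\begin{equation}\label{eq:loss}
\|f(0)\|\lesssim\e^{8c_0G}.
\end{equation}

By Lemma \ref{lem:space}, \eqref{eq:gain} also holds for the norm on $|Y|\le\ell$. We now cut off $\widehat f(0)$ to $B$. This preserves the divergence condition and, by Lemma \ref{lem:freq} and \eqref{eq:crude}, changes $f(T)$ by a negligible amount. Finally we take the real or the imaginary part, undo the scaling of $\beta$, and normalize. The conclusion follows from \eqref{eq:gain} and \eqref{eq:loss}, because $\Sigma/4-9c_0>\Sigma/8$ and $G\ge T$. \qed

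\section{The nonlinear instability}\label{sec:nonlin}
All our main results are consequences of the next statement.

\begin{theorem}\label{thm:quant}
Let $R>1/4$ and $\nu\in(0,1/10)$. There are $c,C>0$ with the following property. Let $T\ge C$, $C\le\delta\le T^{1/2-\nu}$ and $a=\delta T^{-1/2}$. Then there are $t_*\in[cT,T]$ and a solution $(u,b)\in C([0,t_*];H^\infty)$ of \eqref{eq:B}, with mean-free data $\bar f_{in}+g_{in}$, such that
\begin{gather}
\|\bar f_{in}\|_{\cW^{1/2,1}}+\delta^{-\frac12}\|\bar f_{in}\|_{\cG^{1/2,1}}\le Ca,\qquad \|g_{in}\|\le\e^{-c\delta T},\qquad \operatorname{supp}\widehat g_{in}\subset\{|\xi|\le CT^2\},\label{eq:q1}\\
\|(u,b)(t)\|_{L^\infty}\le Ca\jap t^{-\frac12}\ \text{ on }[0,t_*],\qquad \|u^y(t_*)\|_{L^\infty}\ge aT^{-\frac12-\nu}.\label{eq:q2}
\end{gather}
\end{theorem}

We first show how it implies the results of the introduction.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:W}]
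We may assume that $\nu$ is so small that $2s-1<1/2-\nu$. Apply Theorem \ref{thm:quant} with $\nu/2$ in place of $\nu$, and with $\delta=C_0T^{2s-1}$. If $C_0$ is large in terms of $R,\nu,\lambda$, then
\[
\|g_{in}\|_{\cG^{\lambda,s}}+\|g_{in}\|_{\cW^{\lambda,s}}\lesssim T^2\exp\big(\lambda(CT^2)^s-cC_0T^{2s}\big)\le\e^{-T}.
\]
Since $s<1$, we also have
\[
\|\bar f_{in}\|_{\cG^{\lambda,s}}\lesssim\delta^{\frac12}a\approx T^{3s-2},\qquad \|\bar f_{in}\|_{\cW^{\lambda,s}}\lesssim a\approx T^{2s-\frac32}.
\]
For Theorem \ref{thm:main} take $T=C_1\eps^{-1/(2-3s)}$ with $C_1$ large, so that $a\approx\eps T^{1/2-s}$. For Theorem \ref{thm:W} take $T=C_1\eps^{-2/(3-4s)}$, so that $a\approx\eps$. In both cases \eqref{eq:q2} gives the conclusion for small $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
For $k\ne0$, the Fourier coefficients in $x$ satisfy $\|u^y_k\|_{L^\infty}^2\lesssim\|u^y_k\|\,\|ku^x_k\|$, by incompressibility. Summing in $k$,
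\[
\|u^y\|_{L^\infty}\lesssim\|\de_x^2u^y\|^{\frac12}\|\de_xu^x\|^{\frac12}.
\]
Moreover, $\|\de_x^mu\|\le\|\de_x^m\omega\|$ for $m\ge1$. By interpolation, \eqref{eq:BBCD} therefore implies $\|u^y\|_{L^\infty}\lesssim_\nu\eps\jap t^{-1+\nu}$ for every $\nu>0$. This contradicts \eqref{eq:main} for small $\nu$ and $\eps$.
\end{proof}

\subsection{Scaled norms and control by the vertical velocity}
From now on $\ell=K\delta$ and we work in the variables $(x,y)$. Constants may depend on $R$ and $\nu$. Fix $p=4/\nu$ and define
\[
\|g\|_m=\frac1{\mathsf m}\sum_{i+j\le m}\|D_x^iD_y^jg\|_{L^p},\qquad \mathsf m=\delta\,T^{-1-\frac2p},\qquad D=T^{-1}\nabla .
\]
This is the $W^{m,p}$ norm of $Tg/\delta$ on the cylinder dilated by $T$. The Sobolev embedding $W^{1,p}\subset L^\infty$ and the $L^p$ bounds for the Riesz transforms hold on this cylinder uniformly in $T$. Hence, for $m\ge1$,
\begin{equation}\label{eq:bil}
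\|g\|_{L^\infty}\lesssim aT^{-\frac12}\|g\|_1,\qquad \|\cB(f,f')\|_m\lesssim_m\delta\|f\|_m\|f'\|_{m+1}.
\end{equation}
By \eqref{eq:L} and \eqref{eq:wave4}, solutions of $\de_tf=\cL f+g$ satisfy
\begin{equation}\label{eq:crudem}
\frac{\dd}{\dd t}\|f\|_m\le C_m\delta\|f\|_m+\|g\|_m .
\end{equation}
The next lemma shows that exponential growth is always carried by $w^y$. Let $\gamma=\Sigma\delta/32$.

\begin{lemma}\label{lem:boot}
Let $m\ge0$ and $n\ge1$, and write $\tn g_m=\sup_{t\le T}\e^{-n\gamma t}\|g(t)\|_m$. If $\delta$ is large in terms of $m$, every $H^\infty$ solution of $\de_tf=\cL f+g$ with $\nabla\cdot w=0$ satisfies
\[
\tn f_m\lesssim_m\|f(0)\|_m+\tn{w^y}_0+\delta^{-1}\tn g_m .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the right-hand side plus $\delta^{-1}\tn f_m$. It is enough to prove $\tn f_m\lesssim_mZ$. The flow of $\cT$ preserves area, so
\begin{equation}\label{eq:tr}
\tn z_0\le\|z(0)\|_0+\gamma^{-1}\tn{\cT z}_0
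\end{equation}
for every function $z$. By \eqref{eq:wave4}, the only entry of the velocity gradient of the wave that is not $O(1)$ is $\de_y\bar u^x$. Thus \eqref{eq:L} gives $\|\cT w\|_0\lesssim\delta\|w^y\|_0+\|f\|_0+\|g\|_0$, and so $\tn w_0\lesssim Z$.

For the same reason, the commutator $[\cT,D_x^iD_y^j]z$ consists of three kinds of terms:
\begin{itemize}
\item derivatives of order less than $i+j$, with coefficients $O(\delta)$;
\item $D_x^{i+1}D_y^{j-1}z$, if $j\ge1$, with a coefficient $O(\delta)$;
\item derivatives of order $i+j$, with coefficients $O(1)$.
\end{itemize}
Order the pairs $(i,j)$ first by $i+j$ and then by $j$. Applying \eqref{eq:tr} successively, we get
\begin{equation}\label{eq:tr2}
\tn z_l\lesssim_l\|z(0)\|_l+\delta^{-1}\tn{\cT z}_l+\delta^{-1}\tn z_l .
\end{equation}

Assume that $\tn w_l\lesssim Z$ for some $l<m$. The function $\varpi=T^{-1}\operatorname{curl}w$ satisfies
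\[
\cT\varpi=-w\cdot D\bar\omega-ND_x\beta+T^{-1}\operatorname{curl}g^w,
\]
where $g^w$ is the velocity component of $g$. Hence $\|\cT\varpi\|_l\lesssim\delta\|w\|_l+\|f\|_m+\|g\|_m$, and \eqref{eq:tr2} gives $\tn\varpi_l\lesssim Z$. Since $\|w\|_{l+1}\lesssim\|w\|_0+\|\varpi\|_l$, induction yields $\tn w_m\lesssim Z$. Finally, $\|\cT\beta\|_m\lesssim\delta\|w\|_m+\|g\|_m$, and \eqref{eq:tr2} gives $\tn\beta_m\lesssim Z$.
\end{proof}

\subsection{The approximate solution}
Let $M$ be an integer, chosen below in terms of $R$ and $\nu$ only. We take $\delta$ large enough for Lemma \ref{lem:boot} to apply with all $m\le M+2$. Let $f_1$ be the solution of Proposition \ref{prop:lin}. For $2\le n\le M$ define $f_n=(w_n,\beta_n)$ on $[0,T]$ by
\[
\de_tf_n=\cL f_n+\sum_{i+j=n}\cB(f_i,f_j),\qquad f_n(0)=0 .
\]
Set
\begin{equation}\label{eq:Lambda}
\Lambda=\max_{1\le n\le M}\ \max_{0\le t\le T}\ \e^{-\gamma t}\|w_n^y(t)\|_0^{1/n},
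\end{equation}
and let $t_*$ be a time at which the maximum is attained.

Bernstein's inequality gives $\|f_1(0)\|_m\le T^{C_m}$. Proposition \ref{prop:lin} and H\"older's inequality give $\|f_1(T)\|_0\ge T^{-C}\e^{\Sigma G/8}$. Since $\gamma T=\Sigma G/32$, Lemma \ref{lem:boot} with $n=1$ and $m=0$ implies that, for large $T$,
\begin{equation}\label{eq:Lbig}
\Lambda\ge\e^{\Sigma G/16}\ge\|f_1(0)\|_{M+2}.
\end{equation}
On the other hand, \eqref{eq:bil} and \eqref{eq:crudem} give $\|f_n(t)\|_0\le T^{C_M}\e^{C_M\delta t}$. Comparing with \eqref{eq:Lambda} and \eqref{eq:Lbig}, we find $t_*\ge cT$.

By induction on $n$, Lemma \ref{lem:boot} together with \eqref{eq:bil}, \eqref{eq:Lambda} and \eqref{eq:Lbig} yields
\[
\|f_n(t)\|_{M+3-n}\lesssim_M(\Lambda\e^{\gamma t})^n,\qquad 1\le n\le M .
\]
Therefore the normalized terms $g_n=(\Lambda\e^{\gamma t_*})^{-n}f_n$ satisfy
\begin{equation}\label{eq:gn}
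\|g_n(t)\|_3\lesssim_M\e^{-n\gamma(t_*-t)},\qquad \max_{n\le M}\|g_n^y(t_*)\|_0=1,
\end{equation}
where $g_n^y$ is the vertical velocity component of $g_n$. For $0<\rho\le1$, let $f^{\rm app}=\sum_{n\le M}\rho^ng_n$ and
\[
\mathcal R=\cL f^{\rm app}+\cB(f^{\rm app},f^{\rm app})-\de_tf^{\rm app}=\sum_{i,j\le M,\ i+j>M}\rho^{i+j}\cB(g_i,g_j).
\]
For $t\le t_*$ we then have
\begin{equation}\label{eq:app}
\|f^{\rm app}(t)\|_3\lesssim_M\rho\,\e^{-\gamma(t_*-t)},\qquad \|\mathcal R(t)\|_2\lesssim_M\delta\big(\rho\,\e^{-\gamma(t_*-t)}\big)^{M+1}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:quant}}
Let $f=(w,\beta)$ be the local $H^\infty$ solution of \eqref{eq:NL} with data $g_{in}=\rho\,g_1(0)$. It can be continued as long as its gradient stays bounded. The remainder $r=f-f^{\rm app}$, with velocity component $r^w$, satisfies
\[
\de_tr=\cL r+\cB(f,r)+\cB(r,f^{\rm app})+\mathcal R,\qquad r(0)=0 .
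\]
The term $\cB(f,r)$ loses no derivative. Its transport part $w\cdot\nabla r$ contributes only commutators to the $L^p$ estimates. Its pressure part is
\[
\Q(w\cdot\nabla r^w)=\nabla\Delta^{-1}\operatorname{tr}(\nabla w\,\nabla r^w).
\]
Since $W^{1,p}$ is an algebra, both contributions are $\lesssim\delta\|f\|_2\|r\|_2$ in the norm $\|\cdot\|_2$. With \eqref{eq:bil} and \eqref{eq:crudem}, we obtain
\[
\frac{\dd}{\dd t}\|r\|_2\le C_*\delta\big(1+\|f^{\rm app}\|_3+\|r\|_2\big)\|r\|_2+\|\mathcal R\|_2,
\]
where $C_*$ does not depend on $M$. We now fix $M$ so that $(M+1)\Sigma/32\ge3C_*+1$. Let $\rho\le\rho_0$, with $\rho_0$ small in terms of $M$. By \eqref{eq:app}, Gr\"onwall's inequality and a continuity argument, the solution exists on $[0,t_*]$ and
\begin{equation}\label{eq:rem}
\|r(t)\|_2\lesssim_M\big(\rho\,\e^{-\gamma(t_*-t)}\big)^{M+1},\qquad \|f(t)\|_2\lesssim\e^{-\gamma(t_*-t)}.
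\end{equation}

It remains to choose $\rho$. The Vandermonde matrix $((j/M)^n)_{1\le j,n\le M}$ is invertible. By \eqref{eq:gn}, one of the values $\rho=j\rho_0/M$, $1\le j\le M$, therefore satisfies
\[
\Big\|\sum_{n\le M}\rho^ng_n^y(t_*)\Big\|_0\ge c_M\rho_0^M .
\]
The remainder is $O_M(\rho_0^{M+1})$. Fixing $\rho_0$ small, independently of $T$ and $\delta$, we conclude that
\begin{equation}\label{eq:Lp}
\|w^y(t_*)\|_{L^p}\gtrsim\mathsf m .
\end{equation}

To pass to $L^\infty$ we need an upper bound in $L^2$. Let $1/p_*=1/2-1/p$. The energy identity for \eqref{eq:NL}, with \eqref{eq:wave3} and \eqref{eq:rem}, gives
\[
\frac{\dd}{\dd t}\|f\|\le\|f\|+\|w\|_{L^p}\|\nabla\bar f\|_{L^{p_*}}\le\|f\|+C\delta\,\ell^{\frac1{p_*}}\,\mathsf m\,\e^{-\gamma(t_*-t)}.
\]
We may assume $\gamma\ge2$, and by \eqref{eq:Lbig} we have $\|f(0)\|\le\Lambda^{-1}\e^{-\gamma t_*}\le\mathsf m\,\e^{-\gamma t_*}$. Hence $\|f(t_*)\|\lesssim\mathsf m\,\ell^{1/2-1/p}$. Combining this with \eqref{eq:Lp} and $\|w^y\|_{L^p}\le\|w^y\|^{2/p}\|w^y\|_{L^\infty}^{1-2/p}$, and using $\ell\le T$, we get
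\[
\|w^y(t_*)\|_{L^\infty}\gtrsim\mathsf m\,\ell^{-\frac1p}\ge aT^{-\frac12-\frac3p}.
\]

Set $(u,b)=\bar f+f$ and $\bar f_{in}=\bar f(0)$. Since $t_*\ge cT$, \eqref{eq:wave1} gives $\|\bar u^y(t_*)\|_{L^\infty}\lesssim aT^{-3/2}$. As $3/p<\nu$, the lower bound in \eqref{eq:q2} follows for large $T$. The upper bound follows from \eqref{eq:wave1}, \eqref{eq:bil} and \eqref{eq:rem}. Finally, \eqref{eq:q1} follows from \eqref{eq:wave3}, Proposition \ref{prop:lin} and \eqref{eq:Lbig}. The data are mean-free because $\bar f(0)$ is and $\widehat g_{in}$ vanishes near the origin. \qed

\end{document}
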